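\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,indentfirst}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Var}{Var}
\newcommand{\st}[1]{\medskip\noindent\textbf{#1.}}

\title{Modular Invariance and Rationality of Quantum Hamiltonian Reductions at Arbitrary Levels}
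\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every simple Lie algebra, every nilpotent element and every non-critical level, we determine when a lisse quantum Hamiltonian reduction of the simple affine vertex algebra is rational. The condition is the equality of two integers read off from the root system. It is equivalent to modular invariance of the vacuum trace functions, and it always holds at integer levels.
\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $\g$ be a simple finite-dimensional Lie algebra over $\C$, and let $V_k$ be the simple quotient of the affine vertex algebra $V^k$ of level $k\ne -h^\vee$. Recall \cite{KRW03} that a nilpotent element $f\in\g$ defines the functor $H_f$ of quantum Hamiltonian reduction, hence the vertex algebra
\[
\tW_k(\g,f)=H_f(V_k).\tag{0.1}
\]
A vertex algebra $V$ is called \textit{lisse} if $V/C_2(V)$ is finite-dimensional, and \textit{rational} if its positive energy modules are completely reducible. The problem of finding the lisse rational algebras among (0.1) goes back to \cite{FKW92} and \cite{KW08}. It is the main motivation for studying modular invariance of their characters.

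If $k+h^\vee\notin\Q_{>0}$, then $V_k=V^k$ by \cite{GK07}, and (0.1) is not lisse. We therefore assume throughout that
\[
\kappa:=k+h^\vee=\frac pu,\qquad p,u\in\Z_{>0},\quad\gcd(p,u)=1.\tag{0.2}
\]

For admissible $k$ the problem is solved. The lisse algebras (0.1) were found in \cite{A15}, and all of them are rational \cite{A15b,AvE23,McR21}. Modular invariance of the characters is established by Kac and Wakimoto in \cite{KW25} for principal levels and in \cite{KW25b} for subprincipal ones.

Non-admissible levels give many more lisse algebras, as the recent classification of quasi-lisse $V_k$ shows \cite{ADS26}. Here both answers occur. Some minimal $W$-algebras at negative integer levels are rational \cite{Kaw18,CFKLN25}. Others were conjectured to be rational in \cite{ACK24} and shown to have modular characters in \cite{KW25}. On the other hand, the principal $W$-algebra of type $D_4$ with $\kappa=4/7$ is lisse and not rational \cite{AV26}.

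In this paper we decide the question for all $\g$, $f$ and $k$. Let $\Delta$ be the root system of $\g$, with long roots of square length $2$, and let $r^\vee$ be its lacety. For $\alpha\in\Delta$ put $\alpha^*=\alpha$ if $\gcd(u,r^\vee)=1$, and $\alpha^*=\alpha^\vee$ otherwise. These are the principal and the subprincipal cases. The first of our two integers is
\[
d=d(k)=\#\{\alpha\in\Delta_+\mid(\rho|\alpha^*)\in p\Z\}.\tag{0.3}
\]
It vanishes exactly when $k$ is admissible.

Let $2x$ be the dominant Dynkin characteristic of $f$. Consider the root systems
\[
\Delta_0=\{\alpha\mid(x|\alpha)=0\}\ \subset\ \Delta_{(u)}=\{\alpha\mid(x|\alpha^*)\in u\Z\},\tag{0.4}
\]
with Weyl groups $W_0\subset W_{(u)}$, and put $\pi_0=\prod_{\alpha\in\Delta_0\cap\Delta_+}\alpha/(\rho|\alpha)$. The second integer $n=n(f,u)$ is the least $j\ge0$ for which
\[
D_j=\sum_{w\in W_{(u)}}\eps(w)\,(wx)^j\otimes w\pi_0\ \in S(\h)\otimes S(\h)\tag{0.5}
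\]
is non-zero. Our main result, Theorem 6.1, is the following.

\medskip
\textit{Suppose that $\tW_k(\g,f)$ is non-zero and lisse. Then $n\le d$, and $\tW_k(\g,f)$ is rational if and only if $n=d$. This holds if and only if all its vacuum trace functions are modular for a common subgroup of finite index in $SL_2(\Z)$.}
\medskip

The admissible case is $n=d=0$. The theorem implies that \textit{at an integer level every non-zero lisse algebra $\tW_k(\g,f)$ is rational} (Corollary 7.2). For simply-laced $\g$ it combines with \cite{ADS26} to classify all lisse rational algebras (0.1) (Corollary 7.1). It also produces lisse non-rational $W$-algebras with $f$ neither principal nor minimal.

The proof expresses the trace functions of (0.1) through a single vector-valued theta form. Its coefficients are governed by a Kazhdan--Lusztig cell of an affine Weyl group. We show that they are sums of exponentials exactly when $n=d$. In that case a result on traces of finite $W$-algebras (Proposition 3.1) shows that the $S$-transform of the vacuum trace function is a combination of traces on modules. Rationality then follows from theorems of McRae \cite{McR21} and Gainutdinov--Runkel \cite{GR20}.

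The link between non-admissible levels and affine cells is due to Bezrukavnikov, Kac and Krylov \cite{BKK24} in the subregular case, and to Shan, Yan and Zhao \cite{SYZ25,SYZ26} in general. The two nilpotent orbits of Section 5 are, for simply-laced $\g$, given by the constructions in the conjectures of the latter authors.

Two questions are not treated here. We do not consider simple $W$-algebras for which $H_f(V_k)=0$, such as those of \cite{ACKLS26}. Nor do we claim that modularity of the character alone implies rationality.

For affine Lie algebras and theta forms we follow \cite{K90}, and for cells we follow \cite{L03}.

\section{Recollection on quantum Hamiltonian reduction}

We identify the Cartan subalgebra $\h$, of dimension $\ell$, with $\h^*$. Let $W$, $Q$, $Q^\vee$ be the Weyl group, the root lattice and the coroot lattice. Let $\g=\bigoplus_{j\in\frac12\Z}\g_j$ be the eigenspace decomposition of $\mathrm{ad}\,x$, so that $f\in\g_{-1}$. Write $\cW=H_f(V^k)$ and $\tW=\tW_k(\g,f)$.

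Consider graded $\widehat\g$-modules of level $k$ on which $\g[t]$ acts locally finitely. By \cite{A15}, their BRST cohomology is concentrated in degree $0$, so $H_f$ is exact. By the same paper, the associated varieties satisfy
\[
\Var(\tW)=\Var(V_k)\cap\cS_f,\qquad \tW\ne0\iff f\in\Var(V_k),\tag{1.1}
\]
where $\cS_f$ is the Slodowy slice.

Let $V^k(\lambda)$ be the Weyl module with highest weight $\lambda$. The lowest conformal weight of $H_f(V^k(\lambda))$ is
\[
\frac{|\lambda+\rho-\kappa x|^2-|\rho-\kappa x|^2}{2\kappa},\tag{1.2}
\]
which tends to infinity with $\lambda$. Hence, in a bounded range of conformal weights, $H_f$ vanishes on every module whose $L_0$-spectrum starts high enough. In particular, $H_f$ can be applied term by term to infinite character identities.

We recall some facts from \cite{KW04}. The algebra $\cW$ is freely generated by fields of weight $j+1$, indexed by bases of the spaces $\g^f_{-j}$. It satisfies $L_1\cW_1=0$, and its central charge is
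\[
c=\dim\g_0-\tfrac12\dim\g_{1/2}-\tfrac{12}{\kappa}|\rho-\kappa x|^2.
\]
The BRST complex is a product $C^+\otimes C^-$, where $H(C^+)=\C$ and $\cW\subset C^-$. The algebra $C^-$ is generated by currents $J^{(a)}$ with $a\in\g_{\le0}$, ghosts $\varphi^\alpha$ with $(\alpha|x)>0$, and neutral fields $\Phi_\alpha$ with $(\alpha|x)=\frac12$.

The operator $J^{(x)}_0$ grades $C^-$ by non-positive numbers. The component of degree zero is
\[
\cF=V^B(\g_0)\otimes F^{\mathrm{ne}},\tag{1.3}
\]
where $F^{\mathrm{ne}}$ is generated by the $\Phi_\alpha$, and the level $B$ is $\kappa(\cdot|\cdot)$ minus half the Killing form of $\g_0$. The projection $\cW\to\cF$ is the \textit{Miura map}.

The next statement was conjectured in \cite{KRW03,KW08}. We need it as a tool, so we include a proof. It is based on the equivariant $W$-algebra of Arakawa \cite{A18}.

\st{Lemma 1.1} If $\tW\ne0$, then $\tW$ is simple and self-dual.

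\begin{proof}
Let $K=H_f((V^k)^*)$, where $*$ denotes the contragredient module. By exactness, $K$ has the same character as $\cW$, and $\tW$ is the image of the natural map $\cW\to K$. In particular $K_0=\C\mathbf 1$.

We first check that $L_1K_1=0$. Repeat the construction at level $k+\epsilon$ over $R=\C[\epsilon]/(\epsilon^m)$. By exactness we get a free $R$-module $K_R$ lifting $K$. The Shapovalov determinants of $V^k$ are non-zero polynomials in $k$. So for each $j$ there is an $i$, independent of $m$, such that $\epsilon^i$ kills the cokernel of $V^{k+\epsilon}\to(V^{k+\epsilon})^*$ in degrees $\le j$. Taking $j$ large and using (1.2), we see that $\epsilon^i(K_R)_1$ lies in the image of $(\cW_R)_1$, which is killed by $L_1$. The claim follows on taking $m>i$.

Let $\mathcal D$ be the algebra of chiral differential operators on the adjoint group $G$. It contains commuting copies of $V^k$ and $V^{k^*}$, where $k^*=-k-2h^\vee$. Let $\mathbf W=H_f(\mathcal D)$ be its reduction with respect to the first copy. From now on in this proof, $\widehat\g$ acts through the second copy. By \cite[\S\S5--6]{A18}, $\mathbf W$ is simple, its conformal vector is the sum of those of $\cW$ and $V^{k^*}$, and $\mathbf W^{\g[t]}=\cW$.

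At irrational levels $\mathcal D=\bigoplus_\lambda V^k(\lambda)\otimes V^{k^*}(\lambda^*)$. The $G\times G$-isotypic components of each graded piece of $\mathcal D$ are finite-dimensional. By continuity, the same formula therefore gives the joint spectrum of the two operators $L_0$, with multiplicities, at our level. It follows from (1.2) that the joint generalized eigenspaces of the two operators $L_0$ on $\mathbf W$ are finite-dimensional.

The invariant integral on $\mathcal D_0=\C[G]$ defines a homomorphism of $V^k$-modules $\mathcal D\to(V^k)^*$. It extends the natural map on $V^k$ and kills $\g[t^{-1}]\mathcal D$. Applying $H_f$, we get a homomorphism of $\cW$-modules $\varpi:\mathbf W\to K$ which extends $\cW\to K$ and kills $\g[t^{-1}]\mathbf W$.

The coefficient of $\mathbf 1$ in $\varpi$ is then a linear form which kills $L_i\mathbf W$ for $i=0,\pm1$. Such a form defines an invariant bilinear form on $\mathbf W$, since $L_1$ is locally nilpotent. (See \cite{R04}; for half-integer weights one reads $(-1)^{L_0}$ as $e^{\pi iL_0}$.) As $\mathbf W$ is simple, this form is non-degenerate, and so is its restriction to each joint generalized eigenspace.

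Let $\lambda$ be a homogeneous linear form on $K$. Then $\lambda\varpi$ is supported on one joint generalized eigenspace, so $\lambda\varpi=(w,\cdot)$ for some $w\in\mathbf W$. By invariance, $w\in\mathbf W^{\g[t]}=\cW$. The maximal graded ideal of $\cW$ is orthogonal to $\cW$. Hence it is killed by every $\lambda\varpi$, and so maps to zero in $\tW$. Thus $\tW$ is simple, and the form descends to it.
\end{proof}

\section{A criterion for rationality}

In this section $V=\tW$ is non-zero and lisse. Let $V=V^0\oplus V^1$ be its decomposition into integer and half-integer weights, and let $\iota=e^{2\pi iL_0}$.

Let $N$ be a module with conformal weights in $h+\frac12\Z_{\ge0}$. We let $\iota$ act by $(-1)^{2j}$ in weight $h+j$, and put
\[
\ch_N(v,\tau)=\tr_N o(v)q^{L_0-c/24},\qquad Z_N(v,\tau)=\tr_N\iota\,o(v)q^{L_0-c/24}.\tag{2.1}
\]
Here $q=e^{2\pi i\tau}$, and $o(v)$ is the zero mode of $v$. We use the square bracket modes $v[j]$ and the grading $L[0]$ of Zhu \cite{Z96}. For $v$ of $L[0]$-weight $m$ we put
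\[
(SZ)(v,\tau)=\tau^{-m}Z(v,-1/\tau),\qquad (TZ)(v,\tau)=Z(v,\tau+1).
\]

The automorphism $\iota$ is inner. Indeed, $f$ is distinguished, hence even, in a Levi subalgebra containing its $\mathfrak{sl}_2$-triple. So $\exp 2\pi ix$ lies in the center of the corresponding Levi subgroup of $G$, and this center is connected. Therefore
\[
\iota=e^{2\pi iJ_0}\quad\text{for some $J\in V_1$ with $J_0$ semisimple.}\tag{2.2}
\]
In particular, the spectral flow by $J$ identifies $V$-modules with $\iota$-twisted $V$-modules.

The following lemma is the analogue for $\iota$ of Miyamoto's orbifold theorem \cite{Mi15}, which is stated for integer gradings.

\st{Lemma 2.1} The vertex algebra $V^0$ is lisse.

\begin{proof}
Assume $V^1\ne0$, and let $R=V^0/C_2(V^0)$. Fix homogeneous strong generators of $V$ which, together with $\mathbf 1$, give a basis of $V/C_2(V)$. Let $G_m$ be the span of the monomials in which the weights of the generators add up to at most $m$. The associated graded algebra is commutative. Since $V$ is spanned by monomials with pairwise distinct negative modes \cite{GN03,Li05}, we have $V_j\subset G_{C\sqrt j}$ for a constant $C$.

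By induction on $m$, the image of $G_m\cap V^0$ in $R$ is spanned by products of at most $m$ factors. Each factor is the class of a generator in $V^0$, or of an element $b_{(-i)}b'$ with $b,b'$ generators in $V^1$. Suppose the latter classes vanish for large $i$. Then this image lies in weights $\le C'm$, so $R_j=0$ for $j>C'C\sqrt j$, and we are done.

To prove the vanishing, let $\lambda$ be a linear form on $R_j$. Let $b_3=b$ and $b_4=b'$. By self-duality we can choose homogeneous $b_1,b_2\in V^1$ such that $\mathbf 1$ is a coefficient of $Y(b_1,z)b_2$. We have
\[
\lambda\bigl(Y(b_1,z_1)\cdots Y(b_4,z_4)\mathbf 1\bigr)=P(z)\prod_{r<s}(z_r-z_s)^{-e},
\]
where $e$ is independent of $j$, and $P$ is a homogeneous polynomial of degree $j+\mathrm{const}$.

For $v,v'\in V^0$ the series $\lambda(Y(v,z)v')$ has no positive powers of $z$. By associativity, the function above therefore stays bounded when two of the four points are translated to infinity together. So $P$ has degree at most $4e$ along each of these six directions. They span $\C^4$, hence $\deg P\le16e$, and $P=0$ for large $j$. Now send $z_1,z_2$ to infinity and take the appropriate coefficient in $z_1-z_2$. We get $\lambda(Y(b,z)b')=0$, as required.
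\end{proof}

\st{Proposition 2.1} Suppose that $SZ_V=\sum_Ns_NZ_N$, where $N$ runs over the irreducible $V$-modules. Then $V^0$ and $V$ are rational, and $\ch_V$ is fixed by a congruence subgroup of $SL_2(\Z)$.

\begin{proof}
We first transform $\ch_V$, by the method of \cite{KM15}. Let $G_{2j}$ be the Eisenstein series, normalized as in Zhu's recursion, so that $G_2=-\frac1{12}+2q+\cdots$. For $J_0v=0$, this recursion says that inserting $J_0$ in the trace amounts to applying to $v$ the operator
\[
\nabla_\tau=J[-1]-\sum_{j\ge1}G_{2j}(\tau)J[2j-1].
\]
We have $\tau^{L[0]}\nabla_{-1/\tau}\tau^{-L[0]}=\tau\nabla_\tau+J[1]/2\pi i$. Exponentiating, we find that the $S$-transform of $\tr_V\iota\,e^{2\pi itJ_0}o(v)q^{L_0-c/24}$ is
\[
\sum_Ns_N\tr_N\iota\,o(e^{tJ[1]}v)\,q^{L_0+tJ_0+t^2\langle J,J\rangle/2-c/24},\tag{2.3}
\]
where $J_1J=\langle J,J\rangle\mathbf 1$. Both sides are entire in $t$, because the eigenvalues of $J_0$ in weight $j$ are $O(\sqrt j)$ by the spanning sets of \cite{Bu02}. If $v$ has non-zero $J_0$-charge, both sides vanish.

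Put $t=1$. By (2.2), the expression (2.3) becomes $S\ch_V$. Its terms are traces of $\iota$ on the spectral flows of the modules $N$, hence are differences of trace functions of $V^0$-modules. Since $\ch_{V^0}=\frac12(\ch_V+Z_V)$, we obtain
\[
S\ch_{V^0}=\sum_Xs'_X\ch_X,
\]
a sum over the irreducible $V^0$-modules.

The algebra $V^0$ is simple, self-dual and lisse. By \cite[Main Theorems 1 and 2]{McR21}, the last identity implies that its modules form a factorizable finite ribbon category. The same paper shows that then $S\ch_Y=\sum_Xs'_Xh_{Y,X}\ch_X$ for every module $Y$, where $h_{Y,X}$ is the open Hopf link. For irreducible $X$, the map $Y\mapsto h_{Y,X}$ is a homomorphism from the Grothendieck ring to $\C$.

The functions $\ch_Y$ with $Y$ irreducible are linearly independent. So these homomorphisms separate the elements of the complexified Grothendieck ring, which is therefore semisimple. By \cite{GR20}, a factorizable pivotal finite tensor category over $\C$ with this property is semisimple. Thus $V^0$ is rational, and so is its simple current extension $V$. The last claim is the congruence theorem of \cite{DLN15} for $V^0$.
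\end{proof}

A related criterion for rationality is given in \cite{WY26}.

\section{Traces on finite $W$-algebras}

Let $\g'=\bigoplus_{j\in\Z}\g_j$. This is a reductive Lie algebra, in which $f$ is even. Let $G'\subset G$ be the corresponding connected group, $W'$ its Weyl group, and $\cI=\C[\h]^{W'}$. Let $G^\natural\subset G'$ be the centralizer of the $\mathfrak{sl}_2$-triple. It lies in the connected group $G_0$ with Lie algebra $\g_0$. Put
\[
m_0=\deg\pi_0,\qquad\sigma=\C W'\pi_0,\qquad\cP=\{\lambda(\pi_0)\mid\lambda\in\mathrm{Hom}_{W'}(\sigma,\C[\h])\}.\tag{3.1}
\]
Since $f$ is a Richardson element for $\g_0$ in $\g'$, the irreducible $W'$-module $\sigma$ is its Springer representation.

Let $A$ be the Zhu algebra which governs the untwisted $\cW$-modules, filtered by conformal weight. The Zhu functor commutes with BRST cohomology (\cite{DSK06} for even $f$, \cite{Ge24} in general). Hence $A$ is the finite $W$-algebra of $(\g',f)$ with its Kazhdan filtration. Thus its center is $\cI$, and $\mathrm{gr}\,A=\C[\cS]$, where $\cS$ is the Slodowy slice in $\g'$. The Miura map induces the finite Miura embedding $A\to U(\g_0)$, up to a twist by a character of $\g_0$.

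Call $\mu\in\h$ \textit{dominant} if $\mu+\kappa x-\rho$ is the highest weight of a finite-dimensional irreducible $\g_0$-module $E_\mu$. For $a\in A$, the function
\[
P_a(\mu)=\tr_{E_\mu}a\tag{3.2}
\]
extends to a polynomial on $\h$, and $P_1=\pi_0$. So each $\mu\in\h$ gives a $G^\natural$-invariant trace $\tr_\mu:a\mapsto P_a(\mu)$ on $A$.

The central character of $\tr_\mu$ is the $W'$-orbit of a fixed translate of $\mu$. The conformal vector is central in $A$, and it acts by $|\mu|^2/2\kappa+\mathrm{const}$. Hence the translation is $W'$-invariant, and we may take it to be zero.

\st{Proposition 3.1}
\begin{enumerate}
\item[(a)] The polynomials $P_a$ with $a\in A_{\le m}$ are exactly the elements of $\cP$ of degree at most $m_0+m$.
\item[(b)] If a linear combination of the traces $\tr_\mu$ factors through a finite-dimensional quotient of $A$, then it is a linear combination of characters of finite-dimensional $A$-modules.
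\end{enumerate}

\begin{proof}
Let $s=\dim\sigma$, and let $A_\mu$ be the quotient of $A$ with central character $\mu$.

\textit{Step 1: an upper bound.} By Etingof and Schedler \cite{ES10}, the zeroth Poisson homology of the nilpotent part of $\cS$ is canonically isomorphic to the top cohomology of the Springer fiber of $f$. Its $G^\natural$-invariant part thus has dimension $s$. By the graded Nakayama lemma, the $G^\natural$-coinvariants of $\C[\cS]/\{\C[\cS],\C[\cS]\}$ are generated over $\cI$ by homogeneous elements $\bar a_1,\dots,\bar a_s$. Their lifts $a_i$ generate the coinvariants of $A/[A,A]$. In particular,
\[
\dim\bigl(A_\mu/[A_\mu,A_\mu]\bigr)_{G^\natural}\le s.\tag{3.3}
\]

\textit{Step 2: translation} (cf.\ \cite{Go11}). Let $\mathrm{Wh}(N)$ be the $A$-module of coinvariants of a $\g'$-module $N$ with respect to $\g'_{>0}$ and the character $(f|\cdot)$. Let $U$ be a finite-dimensional $G'$-module. Skryabin's equivalence turns tensoring with $U$ into a bimodule $B_U$, with
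\[
\mathrm{Wh}(U\otimes N)=B_U\otimes_A\mathrm{Wh}(N).
\]
Tensoring with $U$ has an exact adjoint which preserves direct sums. Hence $B_U$ is a finitely generated projective right $A$-module, and the trace of left multiplication on it is a map $\Tr_U:A/[A,A]\to A/[A,A]$.

The module $E_\mu$ is the image under $\mathrm{Wh}$ of a module induced from $\g'_{\le0}$. The tensor identity gives
\[
\tr_\mu\circ\Tr_U=\sum_\nu\dim U_\nu\,\tr_{\mu+\nu}\tag{3.4}
\]
for dominant $\mu$, and hence for all $\mu$. For $\nu\in Q$, let $\Tr_\nu$ be the map attached to the virtual character $\sum_{w\in W'}e^{w\nu}$.

Given $\mu$, call $\nu\in Q$ \textit{generic} if the following two conditions hold for $w,w'\in W'$:
\[
w(\mu+\nu)=\mu+w'\nu\ \Rightarrow\ w=w',\qquad \mu+\nu-w'\nu\in W'\mu\ \Rightarrow\ w'=1.
\]
Generic elements are Zariski dense in $\h$, and for them $\mu+\nu$ is regular.

Let $\mu$ be regular and $\nu$ generic. By Kostant's theorem, the left action of $\cI$ on $B_U\otimes_AA_\mu$ factors through a finite-dimensional algebra. So the generalized eigenspace for $\mu+\nu$ is a projective $A_\mu$-module, and the projection onto it is given by an element of $\cI$. Applying (3.4) to this element, we obtain a virtual projective $A_\mu$-module on whose class
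\[
\tr_{w\mu}\ \text{ takes the value }\ \pi_0(w(\mu+\nu)),\qquad w\in W'.
\]

As $\nu$ varies, these vectors in $\C^{W'}$ span a space of dimension $s$. Comparing with (3.3), we conclude:
\[
\text{for regular $\mu$, the classes of projective modules span }\bigl(A_\mu/[A_\mu,A_\mu]\bigr)_{G^\natural}.\tag{3.5}
\]
It also follows that an element of $\C W'$ which kills $\pi_0$ kills every $P_a$. That is, $P_a\in\cP$.

The space of all $P_a$ is stable under $\cI$. By (3.4) it is stable under the difference operators $\sum_we^{\partial_{w\nu}}$, hence under all invariant differential operators with constant coefficients. These two algebras generate the algebra of $W'$-invariant differential operators \cite{LS95}, over which $\cP$ is irreducible. So the $P_a$ exhaust $\cP$.

\textit{Step 3: degrees.} Let $K_0\subset G_0$ be a compact form. If $a\in A_{\le m}$ has symbol $\bar a$, then $\deg P_a\le m_0+m$. The component of this degree is
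\[
\bar P_{\bar a}(\mu)=\pi_0(\mu)\int_{K_0}\bar a(g\mu)\,dg,
\]
where $\bar a$ is pulled back by the classical Miura map $\g_0\to\cS$. This map sends $y$ to the point of $\cS$ conjugate to $f+y$ under $\exp\g'_{>0}$.

For regular $\mu$, the variety $\cS_\mu=\cS\cap G'\mu$ is smooth, affine and symplectic, of dimension $2m_0$. Let $\omega$ be its symplectic form, and let $\mathcal L_\nu$ be the line bundle of weight $\nu$ on $G'\mu$. By Grothendieck's theorem, $c_1(\mathcal L_\nu)^{m_0}$ is represented on $\cS_\mu$ by an algebraic form $\bar a\,\omega^{m_0}$.

The Miura map $G_0w\mu\to\cS_\mu$ is symplectic. As a map to $G'\mu$ it is homotopic to the inclusion: contract $\exp\g'_{>0}$, and scale $f$ to zero. Integrating over the cycle $K_0w\mu$, we get $\bar P_{\bar a}(w\mu)=C\pi_0(w\nu)$, with $C\ne0$ independent of $w$.

So the vectors $(\bar P_{\bar a}(w\mu))_w$ span a space of dimension at least $s$. Therefore $\bar P_{\bar a_1},\dots,\bar P_{\bar a_s}$ are linearly independent over $\cI$. Each element of $\cP$ is a sum $\sum z_iP_{a_i}$ with $z_i\in\cI$, and the leading terms of such a sum cannot cancel. This proves (a).

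\textit{Step 4: proof of (b).} Multiplying by central elements, we may assume that the trace is $\varphi=\sum_wc_w\tr_{w\mu}$ for a single $\mu$.

Suppose first that $\mu$ is regular. Let $\bar A$ be the quotient of $A$ by the largest ideal killed by $\varphi$. There is a unique linear combination $\varphi'$ of irreducible characters of $\bar A$ which agrees with $\varphi$ on the classes of projective $\bar A$-modules. By uniqueness, $\varphi'$ is $G^\natural$-invariant. Then $\varphi=\varphi'$ by (3.5).

In general, we may assume that $c_w$ depends only on $w\mu$. Let $\nu$ be generic, and put $\varphi_\nu=\sum_wc_w\tr_{w(\mu+\nu)}$. By (3.4), the component of $\varphi\circ\Tr_\nu$ with central character $\mu+\nu$ is a positive multiple of $\varphi_\nu$. Likewise, the component of $\varphi_\nu\circ\Tr_{-\nu}$ with central character $\mu$ is $\varphi$. Composition with $\Tr_U$ preserves both the hypothesis and the conclusion of (b). So the regular case, applied to $\varphi_\nu$, completes the proof.
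\end{proof}

\section{Trace functions and theta forms}

For an $A$-module $E$, let $\Ind E$ be the universal positive energy $\cW$-module with top component $E$. For dominant $\mu$, let $\cF_\mu$ be the tensor product of $F^{\mathrm{ne}}$ with the Weyl module over $V^B(\g_0)$ whose top component is $E_\mu$.\st{Lemma 4.1} For $v\in\cW$ and $j\in\frac12\Z_{\ge0}$ there is an element $a_{v,j}\in A$ with the following property. The trace of $o(v)$ in degree $j$ equals $\tr_Ea_{v,j}$ on $\Ind E$, for every finite-dimensional $E$, and it equals $\tr_\mu a_{v,j}$ on $\cF_\mu$. Moreover, $a_{v,0}$ is the class of $v$.

\begin{proof}
The module $\Ind E$ is spanned by the ordered monomials in the creation modes of the free generators, applied to $E$. Let us apply these monomials to the top of $\cF_{\mu+tx}$, where $t\to\infty$. Changing $\mu$ to $\mu+tx$ adds $t(x|a)/z$ to the current $J^{(a)}(z)$.

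For a generator of integer weight $m$, the creation modes, divided by $t^{m-1}$, tend to those of a current plus an expression quadratic in the $\Phi_\alpha$. For a generator of half-integer weight $m$, divided by $t^{m-1/2}$, they tend to those of a linear combination of the $\Phi_\alpha$. The linear parts of these limits are the differentials at $f+x$ of the generators of $\C[\cS_f]$, pulled back to $f+\g_{-1/2}+\g_0$.

These differentials form a basis, because $[\g_{>0},f+x]$ projects isomorphically onto $\g_{>0}$. Hence, for fixed $j$ and almost all $t$, the monomials of degree $j$ applied to a basis of $E_{\mu+tx}$ form a basis of $\cF_{\mu+tx}$ in degree $j$.

These modules $E_{\mu+tx}$ separate the elements of $A$. So the monomials form a basis of $\Ind A$ as a right $A$-module. Let $a_{v,j}$ be the trace of the matrix of $o(v)$ in this basis in degree $j$. The claim on $\Ind E$ is now clear. The claim on $\cF_{\mu+tx}$ holds for almost all $t$, hence for $t=0$, since both sides are polynomial in $t$.
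\end{proof}

For a trace $\varphi$ on $A$, on which the conformal vector acts by a scalar $h$, put
\[
Z^\varphi(v,\tau)=\sum_j(-1)^{2j}\varphi(a_{v,j})\,q^{h+j-c/24}.\tag{4.1}
\]

Next, let $F(\tau,z)$ be holomorphic for $\mathrm{Im}\,\tau>0$ and $z\in\h$. The basic example is $e_\mu=e^{2\pi i(\mu|z)}q^{(\mu|\mu)/2\kappa}$. Put
\begin{gather*}
(SF)(\tau,z)=(-i\tau)^{-\ell/2}e^{-\pi i\kappa(z|z)/\tau}F(-1/\tau,z/\tau),\qquad(TF)(\tau,z)=F(\tau+1,z),\\
\widetilde F=\sum_{w\in W'}wF\otimes w\pi_0,\qquad
G_F=\frac{\sum_{w\in W_0}\eps(w)\,wF}{R_0(\tau,z)\,\mathfrak f(\tau)^{\dim\g_{1/2}}}.\tag{4.2}
\end{gather*}
Here $R_0$ is the normalized Weyl denominator of $\widehat\g_0$, and $\mathfrak f=q^{-1/48}\prod_{j\ge1}(1+q^{j-1/2})$. The function $G_F$ is holomorphic near $z=0$.

The element $\tilde z=J^{(z)}+(\rho-\rho_0-\kappa x|z)\mathbf 1$ of $\cF$ has $L[0]$-weight $1$, where $\rho_0$ is the Weyl vector of $\g_0$. We have
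\[
\tr_{\cF_\mu}\iota\,e^{2\pi io(\tilde z)}q^{L_0-c/24}=G_{e_\mu}.\tag{4.3}
\]

Zhu's recursion \cite{Z96,vE13} reduces the trace of any $v\in\cF$ to the traces of representatives of $S(\g_0)/[\g_0,S(\g_0)]$, that is, of the elements $\tilde z[-1]^m\mathbf 1$. The coefficients are modular forms for $\langle S,T^2\rangle$, and the reduction preserves the total weight. The generating series of the latter traces is $e^{-2\pi^2G_2B(z,z)}$ times the left side of (4.3).

This gives a formula for $Z_N(v,\tau)$ in terms of the character (4.3) of $N$, which is the same for all $\cF$-modules $N$. We define $Z[F]$ by substituting $G_F$ for the character in this formula and restricting to $v\in\cW$. The transformation laws of $R_0$, $\mathfrak f$ and $G_2$ give
\[
SZ[F]=\zeta\,Z[SF],\qquad T^2Z[F]=\zeta'Z[T^2F],\tag{4.4}
\]
where $\zeta,\zeta'$ are fixed roots of unity. By Lemma 4.1, we have $Z[e_\mu]=Z^{\tr_\mu}$ for dominant $\mu$, and hence for all $\mu$.

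\st{Proposition 4.1}
\begin{enumerate}
\item[(a)] $Z[F]=0$ if and only if $\widetilde F=0$.
\item[(b)] Let $\tW$ be lisse. Let $F=\sum s_\mu e_\mu$, where $\mu$ runs over finitely many complex translates of a real lattice and $s_\mu$ grows at most exponentially. If $Z[F]$ vanishes on the kernel of $\cW\to\tW$, then it is a linear combination of the functions $Z_N$, with $N$ an irreducible $\tW$-module.
\end{enumerate}

\begin{proof}
(a) We have $Z[F](v,\tau)=P_v(\tau,\partial_z/2\pi i)F|_{z=0}$. For $v$ of weight at most $m$, here $P_v(\tau,\cdot)$ is a polynomial of degree at most $m_0+m$. By (4.1), its coefficients in $q$ are the polynomials $\pm P_{a_{v,j}}\in\cP$. By Proposition 3.1(a), the leading coefficients span $\cP_{\le m_0+m}$. Hence so do the $P_v(\tau,\cdot)$ for generic $\tau$.

Thus $Z[F]=0$ if and only if $F$ is orthogonal to $\cP$. The space $\cP$ is spanned by the polynomials $\sum_w\lambda(w\pi_0)\,w^{-1}P$, with $\lambda\in\sigma^*$ and $P\in\C[\h]$. So this orthogonality means that $\widetilde F=0$.

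(b) Consider series $\sum_hZ^{\varphi_h}$ with finitely many terms below any bound on $\mathrm{Re}\,h$, in which each $\varphi_h$ is a linear combination of traces $\tr_\mu$ and of finite-dimensional characters. The function $Z[F]$ is such a series. So is each $Z_N$, since we can write $N$ in terms of induced modules by triangularity.

Suppose that such a series vanishes on the kernel of $\cW\to\tW$. Take a non-zero $\varphi_h$ with minimal $\mathrm{Re}\,h$. It factors through the Zhu algebra of $\tW$, which is finite-dimensional. By Proposition 3.1(b) and the linear independence of characters, it is a combination of the characters of top components of irreducible $\tW$-modules $N$ of lowest weight $h$.

Subtract the corresponding combination of the $Z_N$ and repeat. The process stops, because $\tW$ has finitely many irreducible modules.
\end{proof}

Now let $N$ be an irreducible module in the block of $V_k$ with finite-dimensional top. Write
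\[
[N]=\sum_\lambda c_N(\lambda+\rho)[V^k(\lambda)],
\]
and extend $c_N$ to a $W$-anti-invariant function on $\rho+Q$. This function grows at most exponentially, since the graded dimensions of $N$ and of $\Lambda(t^{-1}\g[t^{-1}])$ are $e^{O(\sqrt j)}$. Put
\[
\Theta_N=\sum_{\nu\in\rho+Q}c_N(\nu)\,\eta(\nu)\,e_{\nu-\kappa x},\qquad\eta(\nu)=e^{2\pi i(\nu-\rho|x)}=\pm1.\tag{4.5}
\]
The Sugawara weights in this block are integers. So on the support of $c_N$ we have $\eta(\nu)=e^{2\pi ih}$, where $h$ is given by (1.2) with $\lambda+\rho=\nu$. In particular, $\eta(\nu)$ depends there only on $|\nu-\kappa x|$.

\st{Lemma 4.2} If $\iota$ acts on $H_f(N)$ as $e^{2\pi iL_0}$, then $Z_{H_f(N)}=|W_0|^{-1}Z[\Theta_N]$.

\begin{proof}
By exactness it suffices to prove the corresponding formula for $V^k(\lambda)$. Its BRST complex is $C^+\otimes C^-(\lambda)$, where $C^-(\lambda)$ is the $C^-$-module generated by the top component. The weight spaces of $C^-(\lambda)$ are finite-dimensional, so the trace on cohomology equals the supertrace on $C^-(\lambda)$.

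The components of $v\in\cW$ of negative $J_0^{(x)}$-degree have zero supertrace. So we may replace $v$ by its Miura image. The supertrace is then determined by the supercharacter.

In the supercharacter, the currents $J^{(a)}$ with $a\in\g_{<0}$ cancel all ghost modes except the zero modes. What remains is the character of $\cF$ multiplied by
\[
\frac{\sum_{w\in W}\eps(w)e^{w(\lambda+\rho)-\rho}}{\prod_{\alpha\in\Delta_+}(1-e^{-\alpha})}\prod_{(\alpha|x)>0}(1-e^{-\alpha}).
\]
This is the alternating sum of the characters of the modules $\cF_{w(\lambda+\rho)-\kappa x}$, over the shortest representatives $w$ of $W_0\backslash W$. The sign $\eta$ is the value of $\iota$ on their top components.
\end{proof}

\st{Lemma 4.3} Let $\Theta=\sum\psi(\mu)e_\mu$, where $\psi$ is a vector-valued function of at most exponential growth on a lattice in $\Q\Delta$. Suppose that $g(T^m)S\Theta=0$ for some $m>0$ and a non-zero polynomial $g$. Then the translates of $\psi$ under some lattice of rank $\ell$ span a finite-dimensional module. If $g$ has simple roots, this module is semisimple.

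\begin{proof}
Put
\[
X_\gamma F=F(\tau,z+\gamma),\qquad Y_\gamma F=e_{\kappa\gamma}F(\tau,z+\tau\gamma).
\]
Then $Y_\gamma e_\mu=e_{\mu+\kappa\gamma}$, $SX_\gamma=Y_\gamma S$ and $SY_\gamma=X_{-\gamma}S$. For $\gamma$ in a sufficiently divisible lattice, we have $Y_\gamma S\Theta=S\Theta$ and $Y_\gamma^{-1}T^mY_\gamma=X_{m\gamma}T^m$. Hence $g(X_{m\gamma}T^m)S\Theta=0$.

Let $\gamma$ run over a basis of this lattice. The invertible operators $T^m$ and $X_{m\gamma}T^m$ commute. So they generate from $S\Theta$ a finite-dimensional module, which is semisimple if $g$ has simple roots. The same then holds for the operators $X_{m\gamma}$. It remains to apply $S^{-1}$.
\end{proof}

\section{Cells and the coefficients of the theta form}

Let $M=Q^\vee$ in the principal case and $M=Q$ in the subprincipal case. The integral Weyl group of $k\Lambda_0$ is isomorphic to $\hW=W\ltimes M$. This is the reflection group of the hyperplanes $(\alpha^*|\cdot)\in\Z$ in $\h_{\mathbb R}$. We write $\bar g\in W$ for the linear part of $g\in\hW$. The stabilizer $\hW_b$ of the point $b=x/u$ maps isomorphically onto $W_{(u)}$.

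Let $a_0$ be the point of the closed fundamental alcove which is conjugate to $\rho/p$. Let $\hW_I$ be its stabilizer and $w_I$ the longest element of $\hW_I$. The length of $w_I$ is $d$.

Let $C_y=\sum_{g\le y}P_{g,y}(1)\,g$ be the Kazhdan--Lusztig basis of $\C\hW$, and let $c_y$ be the dual basis. Let $\cY$ be the set of $y$ which are longest in $y\hW_I$ and shortest in $Wy$. It parametrizes the modules $N$ of (4.5): the top of $N=L(y)$ has highest weight $p\,ya_0-\rho$. The character formula of Kashiwara and Tanisaki \cite{KT00} says that $c_{L(y)}$ is supported on $p\hW a_0$, and that
\[
c_{L(y)}(p\,ga_0)=c_y(gC_{w_I}).\tag{5.1}
\]
Let $y_0\in\cY$ correspond to $V_k$.

Let $\sigma_u=\C W_{(u)}\pi_0$. For a linear form $\lambda$ on $\C\hW C_{w_I}$, define a function $\hW\to\sigma_u$ by
\[
\phi_\lambda(g)=\sum_{h\in\hW_b}\lambda(h^{-1}gC_{w_I})\,\bar h\pi_0.\tag{5.2}
\]
We write $\phi_y$ when $\lambda=c_y$, and put $\phi=\phi_{y_0}$.

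For $w\in W'$ we have $x-wx\in Q^\vee$. Moreover $\frac1pQ\cap\frac1uQ^\vee=M$. Hence $w$ preserves the coset $\rho-\kappa x+Q$ if and only if $w\in W_{(u)}$. Therefore
\[
\widetilde\Theta_{L(y)}=\sum_{w\in W'/W_{(u)}}w\Bigl(\sum_{g\in\hW/\hW_I}\eta(p\,ga_0)\,e_{p(ga_0-b)}\otimes\phi_y(g)\Bigr),\tag{5.3}
\]
and the terms of the outer sum are supported on disjoint cosets of $Q$. By Lemma 4.2 and Proposition 4.1(a), $H_f(L(y))=0$ if and only if $\phi_y=0$.

\st{Lemma 5.1} The representation $\chi=\sigma_u\otimes\eps$ of $W_{(u)}$ is special. The first degree in which it occurs in $S(\h)$ is $n$, and the first tensor factors of $D_n$ span its unique copy in that degree.

\begin{proof}
The representation $\sigma_u$ is obtained by truncated induction from the sign representation of the parabolic subgroup $W_0$, so it is special. Tensoring with $\eps$ preserves special representations, with three exceptions \cite{C85}. They occur in degree $11$ for $E_7$, and in degrees $11$ and $26$ for $E_8$.

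An exception would require a component $E_7$ or $E_8$ of $\Delta_{(u)}$ which meets $\Delta_0$ in $A_4+A_1$. Since $f$ is even in $\g'$, we would get an even nilpotent element of $E_7$ or $E_8$ whose zero labels form $A_4+A_1$ or $A_4+2A_1$. The tables of \cite{C85} contain no such element. So $\chi$ is special.

Thus $\chi$ is the Springer representation of a nilpotent element $e$ of a reductive Lie algebra with root system $\Delta_{(u)}$. It first occurs, with multiplicity one, in degree $n'=\dim\cB_e$, where $\cB_e$ is the Springer fiber. There it is spanned by the polynomials $\lambda\mapsto\int_Cc_1(\lambda)^{n'}$, where $C$ runs over the components of $\cB_e$.

The tensor $D_j$ is anti-invariant. So its first factors span either zero or a copy of $\chi$. It remains to show that $D_{n'}\ne0$.

The module of functions on the orbit $W_{(u)}x$ contains $\chi$ exactly once, and $P\mapsto\sum_w\eps(w)P(wx)\,w\pi_0$ is the projection onto this component. So it suffices to find one of the above polynomials which is non-zero at $x$.

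We have $\chi^{W_0}\ne0$. By \cite{BM83}, $H^*(\cB_e)^{W_0}$ is the cohomology of the image of $\cB_e$ in the partial flag variety of type $\Delta_0$. Hence some component $C$ has an image of dimension $n'$. The class defined by $x$ is ample on this variety, so the integral over $C$ is non-zero.
\end{proof}

Let $\g^M$ be the simple Lie algebra whose roots are the coroots of the $\alpha^*$. Lusztig \cite{L89} matched the two-sided cells of $\hW$ with the nilpotent orbits of $\g^M$. We use the following properties of this bijection.
\begin{itemize}
\item The value of the $\mathbf a$-function on a cell is the dimension of the Springer fiber of its orbit.
\item The finite cells correspond to the distinguished orbits.
\item Suppose a cell contains the cell of a finite parabolic subgroup attached to a special representation. Then the truncated induction of this representation to $W$ is the Springer representation of the orbit.
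\item The bijection respects the partial orders \cite{B09}.
\end{itemize}

Let $\OO_k$ be the orbit attached in this way to $(\hW_I,\eps)$, and let $\OO_{f,u}$ be the orbit attached to $(\hW_b,\chi)$. Their codimensions in the nilpotent cone are $2d$ and $2n$. After conjugating $\hW_b$ to a standard parabolic subgroup, we can choose in it an element $z$ such that
\[
z\text{ lies in the cell of }\OO_{f,u},\qquad C_z\sigma_u\ne0.\tag{5.4}
\]

\st{Lemma 5.2} If $P$ is a polynomial on $\h$ of degree less than $\mathbf a(y)$, then $\sum_g\eps(g)P_{g,y}(1)\,gP=0$.

\begin{proof}
We use Soergel bimodules \cite{EW14} over the polynomial ring $R$ of the affine Cartan subalgebra. We may replace $P$ by its homogenization in $R$.

Let $B=B_{s_1}\cdots B_{s_m}$ correspond to a reduced expression of $y$, and let $B'$ be the product in the reverse order. For $\psi\in\mathrm{End}\,B$, compose the nested cups $R\to BB'$, the map $\psi\otimes1$, and the nested caps $BB'\to R$. This gives an element $t(\psi)\in R$.

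After localization, $B$ splits into standard bimodules indexed by subexpressions, and $t(\psi)$ is a weighted sum of the diagonal entries of $\psi$. For $m=1$ the weights are $1$ and $-1$, because right multiplication by $P$ gives $P-s_1P$. In general the weights multiply. So the weight of a subexpression with product $g$ is $\eps(g)$.

Let $\psi$ be right multiplication by $P$ on the summand $B_y$, extended by zero. Then $t(\psi)$ is the sum in the lemma, and it is homogeneous of degree $\deg P$.

On the other hand, $t(\psi)$ factors through $B_yB'$. This is a sum of shifts of bimodules $B_w$ with $\mathbf a(w)\ge\mathbf a(y)$. By Soergel's Hom formula, a non-zero homogeneous composition $R\to B_w\to R$ is a polynomial of degree at least $l(w)-2\deg P_{1,w}$. This number is at least $\mathbf a(w)$, by property P1 of \cite{L03}. Hence $t(\psi)=0$.
\end{proof}

Let $\Gamma$ be the left cell of $w_I$. It consists of the $y$ which are longest in $y\hW_I$ and have $\mathbf a(y)=d$. The cell module $\cN$ is the quotient of $\C\hW C_{w_I}$ by the span of the $C_y$ with $\mathbf a(y)>d$.

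Let $\Pi$ be the product of the $d$ positive affine roots which vanish at $a_0$, and put
\[
\xi(g)=\eps(g)\,(g\Pi)(0).\tag{5.5}
\]
This linear form plays the role of the quantum dimension of tilting modules (cf.\ \cite{O01}). By Lemma 5.2 it is a linear form on $\cN$. It is anti-invariant under $W$ on the left. Hence $\xi=\sum_{y\in\Gamma\cap\cY}\xi(C_y)c_y$ on $\C\hW C_{w_I}$.

We identify the class of $C_y$, for $\mathbf a(y)=d$, with the basis element $t_y$ of Lusztig's asymptotic ring. By \cite[Chapter 18]{L03}, the following holds.
\begin{itemize}
\item Left multiplication in this ring commutes with the right action of $\hW$.
\item $t_yt_{w_I}=t_y$ for $y\in\Gamma$.
\item If the $t_y$ are declared orthonormal, then multiplication by $t_{y^{-1}}$ is adjoint to multiplication by $t_y$.
\end{itemize}
The first two properties show that, for $w\in\Gamma\cap\Gamma^{-1}$, right multiplication by $C_w$ on $\cN$ is right multiplication by $|\hW_I|t_w$. So $C_{w_I}\C\hW C_{w_I}$ acts on $\cN$ through the algebra $\cJ$ spanned by these $t_w$.

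\st{Lemma 5.3} We have $y_0\in\Gamma$, and $t_{y_0}\cJ$ is the span of the $t_y$ with $y\in\Gamma\cap\cY$.

\begin{proof}
The classes of the $C_y$ with $y\in\cY$ form a basis of the $\eps$-coinvariants of $W$ in $\C\hW C_{w_I}$. Identify this space with the finitely supported anti-invariant functions on $p\hW a_0\subset\rho+Q$.

If $g\le y_0$, then $|ga_0|\le|y_0a_0|$. Every regular integral weight of length at most $|\rho|$ is conjugate to $\rho$. So $C_{y_0}$ becomes a non-zero multiple of $A_\rho=\sum_w\eps(w)e^{w\rho}$. As $\rho$ is regular, $\xi(y_0)\ne0$. Hence $\xi(C_{y_0})\ne0$, and $y_0\in\Gamma$ by Lemma 5.2.

Every function in our space is the product of $A_\rho$ and an element of $\C[Q]^W$. Multiplication by such an element, followed by restriction to $p\hW a_0$, is an endomorphism of the $\hW$-module $\C\hW C_{w_I}$. So it is right multiplication by an element of $C_{w_I}\C\hW C_{w_I}$. Finally, right multiplication by $\cJ$ preserves right cells, hence preserves the span in the statement.
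\end{proof}

Call a function on $\hW$ \textit{finite} if it is a matrix coefficient of a finite-dimensional module, and \textit{exponential} if this module can be chosen semisimple. Both properties can be tested on the translates under a subgroup of finite index in $M$. An exponential function is a linear combination of exponentials on each coset of $M$.

\st{Proposition 5.1}
\begin{enumerate}
\item[(a)] $\phi\ne0$ if and only if $\OO_k\subset\ol{\OO_{f,u}}$.
\item[(b)] If $\phi$ is non-zero and finite, then $\OO_k$ is distinguished.
\item[(c)] If $\phi$ is non-zero and finite, then it is exponential if and only if $n=d$.
\end{enumerate}

\begin{proof}
By Lemma 5.3 and adjointness, each $c_y$ with $y\in\Gamma\cap\cY$ is obtained from $c_{y_0}$ by the right action of $\cJ$. Hence $\phi_y$ lies in the span $\mathcal E$ of the right translates of $\phi$, and $\phi_\xi$ is a pointwise limit of elements of $\mathcal E$.

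(a) If $\phi\ne0$, then (5.2) defines a non-zero $\hW_b$-homomorphism $\cN\to\sigma_u$. By (5.4), $C_z\cN\ne0$. So $w_I\le_{LR}z$, and $\OO_k\subset\ol{\OO_{f,u}}$.

Conversely, assume this inclusion. We claim that
\[
\text{on some coset of $M$, $\phi_\xi$ is a non-zero polynomial of degree $d-n$.}\tag{5.6}
\]
This implies that $\mathcal E\ne0$, and so $\phi\ne0$.

Let $\pi$ be the top homogeneous component of $\Pi$. Let $g$ be $w\in W$ followed by the translation by $\gamma\in M$. Then
\[
\phi_\xi(g)=\pm|\hW_I|\sum_{h\in W_{(u)}}\eps(h)\,(w\pi)(b-wa_0-\gamma-hb)\;h\pi_0 .
\]
By Taylor's formula, this is a polynomial in $\gamma$ of degree at most $d-n$. Its component of degree $d-n$ is a non-zero multiple of $D_n(\partial)\,w\pi$.

The polynomials $w\pi$ span the Springer representation $E\subset S^d(\h)$ of an element $e\in\OO_k$. By Lemma 5.1, the first factors of $D_n$ generate the Springer representation $E'\subset S^n(\h)$ of an element $e'\in\OO_{f,u}$. So (5.6) will follow if $E$ lies in the ideal generated by $E'$, for then $E'(\partial)E\ne0$.

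The preimage of the Slodowy slice at $e$ in the Springer resolution retracts onto $\cB_e$, and it contains a conjugate of $\cB_{e'}$. Hence the map $S(\h)\to H^*(\cB_{e'})$ factors through $H^*(\cB_e)$. It follows that $E'$ has a non-zero image in the part $H$ of $H^*(\cB_e)$ fixed by the component group.

By Kato's theorem \cite{Ka15}, the dual of $H$ is generated over $S(\h)$ by its top component. Thus every non-zero graded $W$-stable $S(\h)$-submodule of $H$ contains the top component of $H$, which is isomorphic to $E$. Since $E$ occurs only once in $S^d(\h)$, it lies in the ideal generated by $E'$. This proves (5.6) and (a).

(b) We first show that $\phi_y\ne0$ for every $y\in\Gamma\cap\cY$. By Lemma 5.3 there is a $w\in\Gamma\cap\Gamma^{-1}$ such that $t_{y_0}$ occurs in $t_yt_w=\sum m_{y'}t_{y'}$. Here all $m_{y'}\ge0$. If $\phi_y=0$, then $\sum m_{y'}\phi_{y'}=0$. By (5.3) and Lemma 4.2, the module $\bigoplus H_f(L(y'))^{\oplus m_{y'}}$ then has zero character. This contradicts $\phi\ne0$.

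The finite-dimensional space $\mathcal E$ embeds in the functions on a finite subset of $\hW$. Only finitely many $\phi_y$ are non-zero on this subset. Hence $\Gamma\cap\cY$ is finite.

This set contains the intersection of $\Gamma$ with the right cell of $y_0$. There are finitely many one-sided cells. So each basis element in the two-sided cell of $w_I$ occurs in a product $t_{y_1}t_yt_{y_2}$, with $y$ in this intersection and $y_1,y_2$ in a fixed finite set. Thus the two-sided cell is finite, which proves (b).

(c) If $\phi$ is exponential, then so are all elements of $\mathcal E$. As $\mathcal E$ is finite-dimensional, it contains $\phi_\xi$. A polynomial which is a linear combination of exponentials is constant. So $n=d$ by (5.6).

Conversely, let $n=d$. By (b), $\cN$ and $\cJ$ are finite-dimensional, and $\cJ$ is semisimple by adjointness. Let $\cN'$ be the largest submodule of $\cN$ killed by $C_{w_I}$.

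The module $\cN/\cN'$ is generated by $C_{w_I}\cN=\cJ$, which is a semisimple module over $C_{w_I}\C\hW C_{w_I}$. Each simple summand of $\cJ$ generates a simple submodule of $\cN/\cN'$, because a proper submodule would be killed by $C_{w_I}$. So $\cN/\cN'$ is semisimple.

Let $v\in\cN'$, and let $z$ be as in (5.4), so that $\mathbf a(z)=d$. Lift $v$ to $\C\hW$, and denote its right action by a dot. For $y\in\Gamma^{-1}$ we have
\[
t_y(C_zv)=t_y(t_z\cdot v)=(t_yt_z)\cdot v=0.
\]
Indeed, $t_yt_z$ is a combination of the $t_{y'}$ with $y'\in\Gamma^{-1}$, and $C_{y'}\in C_{w_I}\C\hW$ kills $v$.

The coefficient of $t_{w_I}$ in $t_y(C_zv)$ equals the coefficient of $t_{y^{-1}}$ in $C_zv$. Hence $C_zv=0$. By (5.4), $\sigma_u$ does not occur in $\cN'$. So the homomorphism $\cN\to\sigma_u$ factors through $\cN/\cN'$, and $\phi$ is exponential.
\end{proof}

\section{Modular invariance and rationality}

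\st{Theorem 6.1} Let $k$ be as in (0.2), and suppose that $\tW=\tW_k(\g,f)$ is non-zero and lisse. Then $\OO_k$ is distinguished, $\OO_k\subset\ol{\OO_{f,u}}$, and $n(f,u)\le d(k)$. The following conditions are equivalent:
\begin{enumerate}
\item[(a)] $\tW$ is rational;
\item[(b)] the function $(v,\tau)\mapsto\tr_{\tW}o(v)q^{L_0-c/24}$ is fixed by a subgroup of finite index in $SL_2(\Z)$;
\item[(c)] $n(f,u)=d(k)$;
\item[(d)] $\OO_k=\OO_{f,u}$.
\end{enumerate}
If they hold, then the subgroup in (b) can be taken to be a congruence subgroup, and the integer-graded part of $\tW$ is simple, self-dual, lisse and rational.

\begin{proof}
Let $\Theta=\Theta_{V_k}$. By Lemma 4.2, $Z_{\tW}=|W_0|^{-1}Z[\Theta]$.

The function $Z_{\tW}$ is a genus one conformal block of $\tW^0$, which is lisse by Lemma 2.1. So its $SL_2(\Z)$-translates span a finite-dimensional space \cite{Mi04}. In particular, $SZ_{\tW}$ is killed by a non-zero polynomial in $T^2$. By (4.4) and Proposition 4.1(a), the same holds for $S\widetilde\Theta$. By Lemma 4.3 and (5.3), $\phi$ is finite.

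Proposition 5.1 now gives the first assertions. It also shows that (c), which is then equivalent to (d), holds if and only if $\phi$ is exponential.

If (a) holds, then the untwisted and the $\iota$-twisted Zhu algebras of $\tW$ are semisimple, by (2.2). By \cite{vE13}, $SZ_{\tW}$ is then a linear combination of the functions $Z_N$, which are eigenvectors of $T^2$. If (b) holds, then $SZ_{\tW}$ is fixed by a power of $T^2$, because $Z_{\tW}$ is a multiple of $T\ch_{\tW}$.

In both cases $S\widetilde\Theta$ is killed by a polynomial with simple roots in a power of $T^2$. By Lemma 4.3, $\phi$ is exponential. Thus each of (a) and (b) implies (c).

Conversely, let $\phi$ be exponential. By Schur orthogonality, there is a scalar component $F$ of $\widetilde\Theta$ with $\widetilde F=\widetilde\Theta$. Then $Z[F]=Z[\Theta]$ by Proposition 4.1(a).

By (5.3), $F$ is a finite linear combination of series $\sum_\mu e^{2\pi i(\mu|\beta)}e_\mu$, where $\beta\in\h$ and $\mu$ runs over a coset of a lattice. By the Poisson summation formula, $SF$ has the form required in Proposition 4.1(b). By (4.4), $Z[SF]$ is a non-zero multiple of $SZ_{\tW}$. In particular it vanishes on the kernel of $\cW\to\tW$.

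Hence $SZ_{\tW}$ is a linear combination of the $Z_N$. Lemmas 1.1 and 2.1 and Proposition 2.1 give (a), (b) and the last assertion.
\end{proof}

\section{Applications}

Recall that $V_k$ is \textit{quasi-lisse} if $\Var(V_k)$ lies in the nilpotent cone. All such levels are listed in \cite[Theorem 1.1]{ADS26}. For simply-laced $\g$, the orbit $\OO_k$ is the dense orbit $\OO(p)$ in $\{e\mid(\mathrm{ad}\,e)^{2p}=0\}$ \cite[Theorem 4.2.1]{SYZ25}. In this case $V_k$ is quasi-lisse if and only if $\OO(p)$ is distinguished \cite[Corollary 1.2]{ADS26}.

\st{Corollary 7.1}
\begin{enumerate}
\item[(a)] Let $V_k$ be quasi-lisse. Then $\tW_k(\g,f)$ is non-zero and lisse if and only if the orbit of $f$ is maximal among those with $\OO_k\subset\ol{\OO_{f,u}}$. It is then rational if and only if $\OO_k=\OO_{f,u}$.
\item[(b)] Let $\g$ be simply-laced. Then every non-zero lisse algebra $\tW_k(\g,f)$ arises as in (a).
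\end{enumerate}

\begin{proof}
By (1.1) and Proposition 5.1(a), $f\in\Var(V_k)$ if and only if $\OO_k\subset\ol{\OO_{f,u}}$. The slice in (1.1) is a point exactly when the orbit of $f$ is open in $\Var(V_k)$. Both claims now follow from Theorem 6.1 and the results just recalled.
\end{proof}

For $u=1$ we have $W_{(u)}=W'$, and the definition of $\OO_{f,1}$ is Barbasch and Vogan's description \cite{BV85} of the dual orbit $\mathbf d(G\cdot f)$. The duality $\mathbf d$ reverses the closure order. It satisfies $\mathbf d\mathbf d\,\OO\ge\OO$, with equality for special orbits.

\st{Corollary 7.2} Let $k\ne-h^\vee$ be an integer. If $\tW_k(\g,f)$ is non-zero and lisse, then $f\in\mathbf d\,\OO_k$ and $\tW_k(\g,f)$ is rational.

\begin{proof}
The condition $\OO_k\le\mathbf d(G\cdot f)$ is equivalent to $G\cdot f\le\mathbf d\,\OO_k$. By maximality, $f\in\mathbf d\,\OO_k$. The orbit $\OO_k$ is distinguished, hence even, hence special. So $\OO_{f,1}=\mathbf d\mathbf d\,\OO_k=\OO_k$.
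\end{proof}

\st{Example 7.1} Let $\g=E_8$. The non-zero lisse algebras $\tW_k(\g,f)$ with $k$ a non-critical negative integer are the following. All of them are rational, and a few are one-dimensional.
\[
\begin{array}{c|c||c|c}
-k&f&-k&f\\\hline
1,\dots,6&A_1&17,\,18&2A_2\\
7,\dots,10&2A_1&19,\,20&D_4(a_1)+A_1\\
11,\,12&A_2&21&D_4(a_1)+A_2\\
13,\,14,\,15&A_2+A_1&24&E_8(a_7)\\
16&A_2+2A_1&&
\end{array}
\]
The first entry consists of the minimal $W$-algebras of \cite{ACK24}.

\st{Example 7.2} Let $\g=\mathfrak{so}_{2\ell}$ and $1\le j\le(\ell-2)/2$. Let $f$ have Jordan type $(2^{2j},1^{2\ell-4j})$. Then $\tW_k(\g,f)$ is lisse and rational for $k=-2j$ and for $k=1-2j$. Indeed, at these levels $\OO_k$ has Jordan type $(2\ell-2j-1,2j+1)$, and $f\in\mathbf d\,\OO_k$.

\st{Example 7.3} Let $\g=E_8$, let $f$ be subregular, and let $u=19$. Then $\Delta_0=A_1$ and $\Delta_{(u)}=A_2$, so $n=1$ and $\OO_{f,u}$ is the subregular orbit. For a principal nilpotent element we have $n=3$. On the other hand, $d=1$ for $24\le p\le29$, and $d=2$ for $20\le p\le23$.

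By Corollary 7.1, the algebra $\tW_{-30+p/19}(E_8,f)$ is simple and lisse for $20\le p\le29$. It is rational for $24\le p\le29$, and it is not rational for $20\le p\le23$.

\end{document}
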